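\documentclass[a4paper,11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\BDiff}{BDiff}
\DeclareMathOperator{\Emb}{Emb}\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\STop}{STop}\DeclareMathOperator{\BSTop}{BSTop}
\DeclareMathOperator*{\holim}{holim}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmL}{Theorem}\renewcommand{\thethmL}{\Alph{thmL}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{\Large Characteristic classes and the non-finiteness of diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
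\maketitle

\begin{abstract}\noindent
\textbf{Abstract.} We prove that no compact orientable manifold of dimension at least five has a diffeomorphism group with homotopy finite identity component. In dimension at least six we also show that the ring of characteristic classes of framed fibre bundles with a given closed fibre is never finitely generated.
\end{abstract}

\section{Introduction}

Kontsevich \cite{Ko94} attached characteristic classes to framed bundles of homology discs by integrating over configuration spaces, and Watanabe \cite{Wa09} showed that many of them are non-zero. Prigge \cite{Pr25} extended the construction to framed bundles with an arbitrary closed fibre $M$ of dimension greater than two, assuming that the monodromy acts trivially on cohomology. His paper leaves open whether the new classes are non-zero. Behind this lies a more basic question that does not mention graphs. Does every manifold of high dimension carry infinitely many independent characteristic classes? Or can its diffeomorphism group be as small as a compact Lie group?

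In low dimensions it often is that small. The identity component has the homotopy type of a compact Lie group for all closed surfaces \cite{EE69} and for spherical and hyperbolic $3$-manifolds \cite{Ha83,Ga01,BK23}. Moreover, Kontsevich conjectured that $\BDiff_\partial(M)$ is homotopy finite for $3$-manifolds with non-empty boundary, and this has been proved in the orientable case \cite{HM97,BBS24}.

In high dimensions, Antonelli, Burghelea and Kahn \cite{ABK72} showed that the identity component is not finitely dominated for spheres of dimension at least seven and for a number of other manifolds. Since then much has been learned about particular manifolds, notably discs and solid tori \cite{FH78,We21,KuRW,KrRW,BW26,LM26}. For a general manifold of odd dimension, Ebert \cite{Eb21} showed that the rational homotopy of $\BDiff_\partial(D^d)$ injects in the concordance stable range. A result in a bounded range of this kind does not exclude a finite homotopy type. The purpose of this paper is to exclude it for all orientable manifolds of dimension at least five.

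\medskip
We first describe the classes that we use. A framed smooth $D^d$-bundle is topologically trivial by the Alexander trick. Its vertical tangent bundle is therefore trivial for two reasons, and comparing them gives a stable topological bundle over a $(d+1)$-fold suspension of the base. The $i$-th Hirzebruch class of this bundle is a characteristic class $\ell_i$ of degree $4i-d-1$. We construct families on which it is non-zero and insert them into a disc in $M$. The first result is that they can never be undone there.

\begin{thmL}[Theorem \ref{homotopy}]\label{A}
Let $M$ be a compact, connected, orientable smooth manifold of dimension $d\geq5$ and let $i>d$.
\begin{itemize}
\item[(i)] If $d\geq 6$, then $\pi_{4i-d-2}(\Diff_\partial(M))$ contains an element of infinite order.
\item[(ii)] If $d=5$, then at least one of $\pi_{4i-7}(\Diff_\partial(M))$ and $\pi_{4i-8}(\Diff_\partial(M))$ is infinite.
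\end{itemize}
In particular, the identity component of $\Diff_\partial(M)$ is not finitely dominated.
\end{thmL}

\begin{rem}\leavevmode
\begin{itemize}
\item[(i)] There is no assumption on the fundamental group, the boundary or the tangent bundle, and the degrees depend only on $d$.
\item[(ii)] The elements in (i) are supported in a disc, so they vanish in the homeomorphism group.
\end{itemize}
\end{rem}

The second result concerns cohomology. For a subgroup $\Gamma$ of the oriented mapping class group, let $\Diff_\Gamma(M)$ be the union of the corresponding components. A \emph{framed} bundle is one with a trivialization of its vertical tangent bundle.

\begin{thmL}[Theorem \ref{cohomology}]\label{B}
Let $M$ be a closed, connected, oriented manifold of dimension $d\geq6$. The ring $H^*(B;\Q)$ is not finitely generated in each of the following cases.
\begin{itemize}
\item[(i)] $B=\BDiff_\Gamma(M)$, where $\Gamma$ acts trivially on $H^*(M;\Q)$.
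\item[(ii)] $M$ is framed and $B$ is its component in the classifying space of framed $M$-bundles, or a connected covering space of this component.
\item[(iii)] $B=\BDiff^+(M)$, the dimension $d$ is even, and either $H^*(M;\Q)$ is concentrated in even degrees, or $\chi(M)\neq0$ and $H^*(M;\Q)$ is concentrated in odd degrees and degrees $0$ and $d$.
\end{itemize}
In cases (ii) and (iii) it contains a free graded commutative algebra with one generator in degree $4i-d-1$ for every sufficiently large $i$.
\end{thmL}

\begin{rem}
Case (ii) includes the classifying space of the bundles considered in \cite{Pr25}. Case (iii) includes complex projective spaces and $\#^g(S^n\times S^n)$ for each fixed $g\geq2$. There the new classes have odd degree, so they are not tautological.
\end{rem}

Both theorems need disc bundles in all degrees. Let $P^m=S^{m-1}\cup_pe^m$ be the Moore space for a prime $p$.

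\begin{thmL}[Theorem \ref{discs}]\label{C}
Let $d\geq5$ and $m=4i-d-1\geq2$. For every sufficiently large prime $p$ there is a $D^d$-bundle over $P^m$, framed after adding one trivial line, with $\ell_i\neq0$. If $d\geq6$, there is such a bundle over $S^m$.
\end{thmL}

Classes of this kind were discovered by Weiss \cite{We21}, who also introduced the comparison with the family signature theorem that we use. They were determined in ranges of degrees in \cite{KuRW,KrRW}. For $d\geq6$, their existence over spheres in all degrees is due to Krannich and Kupers \cite{KK25}, so that part of Theorem \ref{C} is not new. We give an independent proof. The idea of using cyclic groups of large prime order together with Wall's hermitian forms comes from Galatius and Randal-Williams \cite{GRW23}, who proved in this way that the Pontryagin classes are algebraically independent in the rationalized cohomology of $\mathrm{BTop}(d)$ for $d\geq4$.

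To our knowledge, the case $d=5$ of Theorem \ref{C} and the construction behind it are new, as are Theorems \ref{A} and \ref{B} in this generality. The bundles are obtained by surgery on families of links of $2$-spheres in $\R^5$ whose components are permuted freely by the cyclic group $C_p$. This group acts freely on the non-empty sublinks with fewer than $p$ components. Together with multiple disjunction, this removes every obstruction to constructing the family in a range of dimensions that grows with $p$.

\section{Preliminaries}

Throughout, $\Lambda$ denotes $\Q$ or $\Z_{(p)}$. We call $p$ \emph{large} if it exceeds a bound depending on the integer $i$ under consideration. The reduced cohomology of $P^m$ with coefficients in $\Z_{(p)}$ is $\Z/p$, in degree $m$. We write $T_vE$ for the vertical tangent bundle of a smooth bundle, $t_vE$ for the vertical tangent microbundle of a topological bundle, and $\int$ for fibre integration. Signs that depend only on conventions are written $\pm$.

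\subsection{Hirzebruch classes of topological bundles}

The homotopy groups of $\mathrm{Top}/\mathrm O$ are finite \cite{KM63,KS77}. For large $p$ the map $\mathrm{BSO}\to\BSTop$ is therefore an isomorphism on $\Lambda$-cohomology in degrees $\leq4i$. Hirzebruch's polynomials then define classes $L_j\in H^{4j}(\BSTop;\Lambda)$ for $j\leq i$, which satisfy the usual product formula. The oriented topological bordism groups are finitely generated and agree rationally with the smooth ones \cite{KS77}. Hence the signature theorem holds for closed oriented topological manifolds.

A \emph{$\Z/p$-manifold} is a compact oriented manifold $N$ whose boundary is identified with $p$ copies of a closed oriented manifold $\beta N$. Identifying these copies gives a space $\overline N$, with a stable tangent bundle and a fundamental class $[N]\in H_*(\overline N;\Z/p)$. The following is a standard consequence of the signature theorem.

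\begin{lem}\label{modp}
Let $p$ be large and $2\leq j\leq i$. Every topological $\Z/p$-manifold $N$ of dimension $4j$ satisfies $\langle L_j,[N]\rangle\equiv\sign N \pmod p$.
\end{lem}
\begin{proof}
The bordism group in dimension $4j-1$ is finite, so its order $c$ is prime to $p$. Choose $Q$ bounding $c$ copies of $\beta N$, and glue $c$ copies of $N$ to $p$ copies of $-Q$ to obtain a closed manifold $N'$. Its stable tangent bundle is pulled back from $\overline N\cup Q$, where its fundamental class is $c[N]$ modulo $p$. By Novikov additivity,
\[c\langle L_j,[N]\rangle\equiv\sign N'=c\sign N-p\sign Q.\qedhere\]
\end{proof}

We also need a consequence of the family signature theorem (see also \cite{RW24}).

\begin{lem}\label{family}
Let $M^d$ be closed and oriented. For all sufficiently large $i$, every oriented topological $M$-bundle $E\to B$ satisfies $\int L_i(t_vE)=0$ in $H^{4i-d}(B;\Q)$.
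\end{lem}
\begin{proof}
Rational homology is spanned by closed stably framed manifolds $Z\to B$. On such a class, $\int L_i(t_vE)$ evaluates to the signature of the total space $E_Z$ of the pullback. By Meyer's theorems \cite{Me72}, this signature is zero if $d$ is odd. If $d$ is even, it is up to sign the signature of $Z$ twisted by $H^{d/2}(M;\R)$. This is the value on $[Z]$ of a class pulled back from $H^{4i-d}(BG;\Q)$, where $G$ is the automorphism group of the integral intersection form of $M$. The group $G$ is arithmetic, so its rational cohomology vanishes in large degrees.
\end{proof}

\subsection{Framed disc bundles}\label{discbundles}

\begin{defn}
A \emph{$1$-framed disc bundle} is a smooth $D^d$-bundle $\mathcal D\to B$, trivialized near the fibrewise boundary, with a trivialization of $T_v\mathcal D\oplus\R$ that is standard near the boundary. We denote the classifying space of such bundles by $X_d$.
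\end{defn}

There is a fibre sequence $\Omega^d\mathrm{SO}(d+1)\to X_d\to\BDiff_\partial(D^d)$. The extra line is a convenience. What matters is that the rank of the framed bundle does not grow with $i$.

The group of homeomorphisms of $D^d$ fixing the boundary is contractible. So $\mathcal D$ has a topological trivialization relative to its boundary, unique up to homotopy, and this trivializes $t_v\mathcal D$. Comparing with the framing gives a map
\[\mu:X_d\longrightarrow\Omega^d\STop.\]
For $f:B\to X_d$, the map $\mu f$ is the clutching function of a stable topological bundle $\xi_f$ over $S^{d+1}\wedge B_+$. We define
\[\ell_i(f)\in H^{4i-d-1}(B;\Lambda)\]
to be the desuspension of $L_i(\xi_f)$. Two properties follow from the construction.

\begin{itemize}
\item[(i)] Boundary connected sum makes $X_d$ a group-like $E_d$-algebra and $\mu$ a map of $E_d$-algebras. Hence $X_d\simeq\Omega BX_d$, and $\ell_i$ is obtained by looping a cohomology class of $BX_d$. In particular, $\ell_i$ is additive.
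\item[(ii)] Let $B$ be connected. A based map $f:\Sigma^kB\to X_d$ is a bundle over $D^k\times B$ that is trivialized over $\partial D^k\times B\cup D^k\times *$. Its total space is a $1$-framed $D^{d+k}$-bundle over $B$, classified by a based map $f':B\to X_{d+k}$. This is the Gromoll map. A topological trivialization of the first bundle is one of the second. So $\xi_{f'}$ and $\xi_f$ agree, and $\ell_i(f')$ is the desuspension of $\pm\ell_i(f)$.
\end{itemize}

\subsection{Multiple disjunction}

A cube of spaces indexed contravariantly by the subsets of a finite set $S$ is \emph{$k$-cartesian} if the map from its value on $S$ to the homotopy limit over the proper subsets is $k$-connected. For $k\geq0$ this map is in particular surjective on components.

\begin{thm}[Goodwillie--Klein \cite{GK15}]\label{GK}
Let $N$ be an $n$-manifold and let $Q_1,\dots,Q_r$, $r\geq2$, be compact manifolds of handle dimensions $q_a\leq n-3$. The cube $S\mapsto\Emb(\coprod_{a\in S}Q_a,N)$ is $\big(3-n+\sum_a(n-q_a-2)\big)$-cartesian.
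\end{thm}

We use this for $n=5$ and $Q_a=S^2\times D^3$, where the $r$-cube is $(r-2)$-cartesian.

\section{Families of links}

For a finite set $S$, let $\cE(S)$ be the space of pairs consisting of an embedding
\[e:S\times S^2\times D^3\longrightarrow\operatorname{int}D^5\times\{1\}\]
and an extension of the standard framing of $D^5\times[0,1]$ to the handlebody
\[W_e=D^5\times[0,1]\ \cup_e\ S\times D^3\times D^3.\]
These spaces are contravariant for injections of finite sets, and $\cE(\emptyset)$ is a point. The space $\cE(\{a\})$ is non-empty because $\pi_2(\mathrm{SO}(6))=0$.

The framing is chosen separately on each handle. So $\cE(S)$ is the homotopy pullback of $\prod_{a\in S}\cE(\{a\})$ along the map from the space of embeddings $e$ to the product of the spaces of embeddings of the components. By Theorem \ref{GK}, the map
\begin{equation}\label{matching}
\cE(S)\longrightarrow\mathcal M(S):=\holim_{S'\subsetneq S}\cE(S')
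\end{equation}
is therefore $(|S|-2)$-connected for $|S|\geq2$.

A point of $\cE(S)$ has a skew-symmetric linking matrix, which is up to sign the intersection form of $W_e$. Let $p$ be an odd prime, and let $C_p$ act on the sphere $S^N$, $N$ odd, by scalar multiplication.

\begin{prop}\label{links}
Let $A$ be a non-empty finite free $C_p$-set and let $(\lambda_{ab})_{a,b\in A}$ be a $C_p$-invariant skew-symmetric integer matrix. If $N\leq p-2$, there is a $C_p$-equivariant map $S^N\to\cE(A)$ whose values have linking matrix $\lambda$.
\end{prop}
\begin{proof}
Let $T_j$ be the homotopy limit of the spaces $\cE(S)$ over the subsets $S\subset A$ with $|S|\leq j$. It is a $C_p$-space. We have $T_0\simeq *$, and $\cE(A)\to T_{|A|}$ is an equivariant map and a weak equivalence. There are equivariant homotopy pullback squares
\begin{equation}\label{square}
\begin{array}{ccc}
T_j&\longrightarrow&\prod_{|S|=j}\cE(S)\\[2pt]
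\downarrow&&\downarrow\\[2pt]
T_{j-1}&\longrightarrow&\prod_{|S|=j}\mathcal M(S).
\end{array}
\end{equation}

We construct equivariant maps $EC_p\to T_j$ for $j<p$ by induction. For $0<j<p$, the group $C_p$ acts freely on the set of $j$-element subsets of $A$. An equivariant map from $EC_p$ to either product in \eqref{square} is thus the same as a collection of non-equivariant maps, one for a representative $S$ of each orbit. The same holds for homotopies. Since $EC_p$ is contractible, lifting a map from $T_{j-1}$ to $T_j$ only requires, for each representative $S$, a component of $\cE(S)$ lying over a given component of $\mathcal M(S)$.

For $j=1$ we take any component. For $j=2$ and $S=\{a,b\}$ we have $\mathcal M(S)\simeq\cE(\{a\})\times\cE(\{b\})$, and we take a link with the given components and linking number $\lambda_{ab}$. Such a link is obtained from the split link by tubing one component to meridians of the other. As $\lambda$ is invariant, the other pairs in the orbit also get the correct linking numbers. For $3\leq j<p$ a component exists because \eqref{matching} is surjective on components.

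By \eqref{matching} and \eqref{square}, the map $T_j\to T_{j-1}$ is $(p-2)$-connected for every $j\geq p$. Hence so is $\cE(A)\to T_{p-1}$. Now $S^N$ is a free $C_p$-complex of dimension at most $p-2$, so the composite $S^N\to EC_p\to T_{p-1}$ lifts to $\cE(A)$ up to equivariant homotopy. The linking matrix of the lift is determined by its image in $T_2$.
\end{proof}

Write $L^N=S^N/C_p$ for the lens space.

\begin{prop}\label{bundles}
Suppose in addition that $\lambda$ is unimodular. Then there are a map $f:L^N\to X_5$ and an oriented topological bundle $\widehat W\to L^N$ with the following properties.
\begin{itemize}
\item[(i)] The fibre $F$ is a closed $2$-connected $6$-manifold with $H_3(F)=\Z[A]$ and intersection form $\pm\lambda$. The monodromy is the permutation action of $C_p$.
\item[(ii)] If $p$ is large, then $\int L_j(t_v\widehat W)=\pm\ell_j(f)$ for $2\leq j\leq i$.
\end{itemize}
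\end{prop}
\begin{proof}
The handlebodies $W_e$ of Proposition \ref{links} form a framed bundle over $S^N$. The group $C_p$ acts on it by permuting the handles and by the identity on $D^5\times[0,1]$. The quotient is a framed bundle $W\to L^N$. Let $\mathcal D\subset\partial W$ be the bundle obtained from $D^5\times\{1\}$ by the surgeries.

The boundary of $W_e$ is simply connected, and it is a homology sphere because $\lambda$ is unimodular. Every homotopy $5$-sphere is diffeomorphic to $S^5$ \cite{KM63}. By the disc theorem, the fibres of $\mathcal D$ are therefore diffeomorphic to $D^5$ relative to the boundary. The framing of $W$ makes $\mathcal D$ a $1$-framed disc bundle, and we let $f$ classify it.

Attach $D^5\times[1,2]\times L^N$ to $W$ along a topological trivialization of $\mathcal D$. The result has the same fibrewise boundary as $D^5\times[0,2]\times L^N$, so we can insert it into $S^6\times L^N$ in place of such a box. This defines $\widehat W$, and (i) is clear.

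The microbundle $t_v\widehat W$ is stably trivialized on $W$ by the framing, and on the rest by a stable framing of $S^6$ that is standard on the box. The two trivializations differ only along $\mathcal D$, and there they differ by $\mu f$. So $t_v\widehat W$ is stably the pullback of $\pm\xi_f$ along a map $\widehat W\to S^6\wedge L^N_+$ of fibrewise degree $\pm1$. This gives (ii).
\end{proof}

\section{Signature classes of disc bundles}

We now choose the form $\lambda$. Fix $i\geq2$, and put $r=2i-3$ and $m=2r=4i-6$. Fix an odd number $N>\max(m,14)$, and let $p\geq N+2$ be a large prime. Write the complex representation ring of $C_p$ as $\Z[t]/(t^p-1)$.

A theorem of Wall \cite[Thm 13A.4]{Wall} says that for every virtual character $\psi$ of $C_p$, the character $4(\psi-\overline\psi)$ is the equivariant signature of a non-singular skew-hermitian form on a free $\Z[C_p]$-module. Since $r$ is odd, this applies to
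\begin{equation}\label{character}
\chi=4(t-t^{-1})^r.
\end{equation}
Choosing a basis of the module gives a free $C_p$-set $A$ and an invariant unimodular skew-symmetric matrix $\lambda$ with equivariant signature $\chi$. Let $f$ and $\widehat W$ be given by Proposition \ref{bundles}.

\begin{prop}\label{lens}
The class $\ell_i(f)\in H^m(L^N;\Z_{(p)})\cong\Z/p$ is non-zero.
\end{prop}
\begin{proof}
Let $2\leq j\leq i$ and $k=2j-3$. Since $2k-1<2p-2$, the lens space $L^{2k-1}\to BC_p$ has order $p$ in the oriented bordism group of $BC_p$ \cite[Thm 36.1]{CF64}. So there is a smooth $\Z/p$-manifold $Z_k$ of dimension $2k$ with $\beta Z_k=L^{2k-1}$, together with a map $\overline Z_k\to L^N$ extending the inclusion. Its fundamental class generates $H_{2k}(L^N;\Z/p)$, because its Bockstein is $[L^{2k-1}]$.

The total space $\widehat W_k$ of the pullback of $\widehat W$ to $Z_k$ is a $\Z/p$-manifold of dimension $4j$. Lemma \ref{modp}, the product formula and Proposition \ref{bundles}(ii) give
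\begin{equation}\label{triangular}
\sign\widehat W_k\equiv\sum_{a=2}^{j}\pm\big\langle L_{j-a}(TZ_k)\,\ell_a(f),[Z_k]\big\rangle\pmod p.
\end{equation}
In Lemma \ref{computation} we show that the left-hand side is zero modulo $p$ for $k<r$, and is $\pm4^{r+1}$ for $k=r$. By induction on $j$, \eqref{triangular} shows that $\ell_j(f)=0$ for $j<i$. For $j=i$ it then shows that $\ell_i(f)\neq0$.
\end{proof}

\begin{thm}\label{discs}
Let $d\geq5$ and $4i-d-1\geq2$.
\begin{itemize}
\item[(i)] For every large $p$ there is a based map $f:P^{4i-d-1}\to X_d$ with $\ell_i(f)\neq0$.
\item[(ii)] If $d\geq6$, there is a based map $f:S^{4i-d-1}\to X_d$ with $\ell_i(f)\neq0$ in rational cohomology.
\end{itemize}
\end{thm}
\begin{proof}
Take the map $L^N\to X_5$ of Proposition \ref{lens}. After multiplying it by a constant map we may assume that it is based. By Section \ref{discbundles}(i), it is adjoint to a map $\Sigma L^N\to BX_5$ on which the delooping of $\ell_i$ is non-zero.

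The space $\Sigma BC_p$ is a wedge of $p-1$ summands, the $a$-th of which has reduced integral homology only in degrees congruent to $2a$ modulo $2p-2$ \cite{Ho72}. As $r<p$, the $r$-th summand is $(m-1)$-connected with $\pi_m\cong\Z/p$. So there is a map $\Sigma P^m\to\Sigma BC_p$ that is an isomorphism on $H_m(-;\Z)$, and hence on $H^{m+1}(-;\Z_{(p)})$. It factors through $\Sigma L^N$ because $N>m$. The adjoint of the composite $\Sigma P^m\to\Sigma L^N\to BX_5$ proves (i) for $d=5$. The other dimensions follow from Section \ref{discbundles}(ii), since $P^m=\Sigma^{d-5}P^{4i-d-1}$.

The homotopy groups of $\BDiff_\partial(D^6)$ are finitely generated by Kupers' theorem \cite{Ku19}, and so are those of $X_6$. Choose a large $p$ for which $\pi_{4i-8}(X_6)$ has no $p$-torsion. Then the map $P^{4i-7}\to X_6$ from (i) is null on the bottom sphere, so it factors through the collapse to $S^{4i-7}$. The value of $\ell_i$ on the resulting sphere is an element of $\Z_{(p)}$ that is non-zero modulo $p$, and hence non-zero. This proves (ii) for $d=6$, and Section \ref{discbundles}(ii) again gives all larger $d$.
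\end{proof}

\section{Characteristic classes of manifold bundles}

Let $M^d$ be closed, connected and oriented, and fix a disc $D^d\subset M$. Put $m=4i-d-1$. Let $P$ be either $S^m$ with $\Lambda=\Q$, or $P^m$ with $\Lambda=\Z_{(p)}$ and $p$ large. For a based map $f:P\to X_d$, let $E_f\to P$ be the smooth $M$-bundle obtained from $M\times P$ by inserting the disc bundle classified by $f$.

\begin{lem}\label{cone}
Let $E\to B$ be an oriented smooth $M$-bundle and let $g:P\to B$ be a map with $g^*E\cong E_f$. Let $B'=B\cup_gCP$, with connecting homomorphism $\delta:H^m(P;\Lambda)\to H^{m+1}(B';\Lambda)$. Then $E$ extends to an oriented topological $M$-bundle $E'\to B'$, and $T_vE\oplus\R$ extends to a vector bundle $T'$ over $E'$, such that
\begin{equation}\label{difference}
\int L_i(t_vE')-\int L_i(T')=\pm\delta\,\ell_i(f).
\end{equation}
\end{lem}
\begin{proof}
The Alexander trick gives a homeomorphism $E_f\cong M\times P$ that is the identity outside the disc. We use it to glue $M\times CP$ to $E$, and call the result $E'$. Over $M\times CP$, let $T'$ be the pullback of $TM\oplus\R$. We glue it to $T_vE_f\oplus\R$ by the identity outside the disc and by the $1$-framing over the disc.

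The stable difference $t_vE'-T'$ is trivialized over $E$ and over $M\times CP$. Over $M\times P$ the two trivializations agree outside the disc and differ by $\mu f$ over it. So the difference is $\pm c^*\xi_f$, where $c:E'\to S^{d+1}\wedge P_+$ is the collapse onto the product of $D^d$ with a collar of $P$ in $CP$.

Since $f$ is based, $\xi_f$ is pulled back from $S^{d+1}\wedge P$, whose reduced cohomology is concentrated in degree $4i$. The product formula gives $L_i(t_vE')=L_i(T')\pm c^*L_i(\xi_f)$. The fibre integral of the last term is $\pm\delta\ell_i(f)$.
\end{proof}

The two terms on the left of \eqref{difference} vanish in high degrees for different reasons. The first is a signature. The second is a polynomial in Pontryagin classes of degree at most $2d+2$, since $T'$ has rank $d+1$.

\begin{thm}\label{homotopy}
Let $M$ be a compact, connected, orientable manifold of dimension $d\geq5$, let $i>d$ and put $m=4i-d-1$. If $f:P\to X_d$ is a based map with $\ell_i(f)\neq0$, then the induced map $P\to\BDiff_\partial(M)$ is not null-homotopic. Consequently, Theorem \ref{A} holds.
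\end{thm}
\begin{proof}
If $M$ has boundary, we extend diffeomorphisms by the identity to its double. So we may assume that $M$ is closed. Suppose that $E_f$ is trivial, and apply Lemma \ref{cone} with $B$ a point. Then $B'=\Sigma P$ and $\delta$ is an isomorphism, so it suffices to show that both terms on the left of \eqref{difference} vanish.

Up to homotopy, $E'$ is obtained from $M$ by attaching cells of dimension at least $m$. Hence
\[H^q(E';\Lambda)=0\qquad\text{for }d<q<m.\]
Every monomial of degree $4i$ in the Pontryagin classes of $T'$ has a factor whose degree lies between $d+1$ and $3d+2$. The assumption $i>d$ gives $m>3d+2$, so this factor is zero. Thus $L_i(T')=0$.

If $P=S^m$, let $Z=S^{m+1}$. If $P=P^m$, let $Z$ be the complement in $S^{m+1}$ of $p$ disjoint discs in a chart, with boundaries identified by translations. In both cases $Z$ is stably framed, compatibly with the identifications, and there is a map $Z\to B'$ whose fundamental class detects $H^{m+1}(B';\Lambda)$. By the signature theorem or Lemma \ref{modp}, the value of $\int L_i(t_vE')$ on this class is the signature of the total space $E'_Z$, taken modulo $p$ in the second case. But $Z$ has homology only in degrees $0$, $m$ and $m+1$, and $d<2i<m$. So $E'_Z$ has no homology in the middle degree $2i$, and its signature is zero. This proves the first statement.

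If $d\geq6$, we apply it to all non-zero multiples of the map in Theorem \ref{discs}(ii). This gives an element of infinite order in $\pi_m(\BDiff_\partial(M))=\pi_{m-1}(\Diff_\partial(M))$.

If $d=5$, suppose that $\pi_m$ and $\pi_{m-1}$ of $\BDiff_\partial(M)$ are both finite. For $p$ not dividing their orders, every map $P^m\to\BDiff_\partial(M)$ is null-homotopic. This contradicts the first statement and Theorem \ref{discs}(i).

Finally, a finitely dominated connected $H$-space has finitely generated homotopy groups, and by the theorems of Hopf and Serre only finitely many of them are infinite.
\end{proof}

We turn to cohomology, with rational coefficients from now on. A class $x\in H^*(E)$ is \emph{integral} over $H^*(B)$ if it satisfies a monic polynomial equation with coefficients in $H^*(B)$.

\begin{prop}\label{hurewicz}
Let $E\to B$ be an oriented smooth bundle with closed connected fibre $M$ and connected base. Suppose that the Pontryagin classes of $T_vE$ are integral over $H^*(B)$. Then the following holds for all sufficiently large $i$. If $f:S^m\to X_d$ is a based map with $\ell_i(f)\neq0$, and $g:S^m\to B$ satisfies $g^*E\cong E_f$, then $g_*[S^m]\neq0$ in $H_m(B)$.
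\end{prop}
\begin{proof}
For each $j\leq(d+1)/2$ choose a homogeneous monic equation for $p_j(T_vE)$, of degree $k_j$ as a polynomial. Call a monomial $p^I$ in these classes \emph{reduced} if the exponent of each $p_j$ is less than $k_j$. Let $R$ be a finitely generated free graded commutative algebra, with a map to $H^*(B)$ whose image contains the coefficients of the equations and the finitely many classes $\int p^I(T_vE)$ for reduced $p^I$. Since $R$ is Noetherian, the kernel $J$ of this map is a finitely generated ideal.

Choose $n$ larger than the degrees of the generators of $R$ and of $J$, of the equations, and of the reduced monomials. This number does not depend on $i$. Let $i$ be so large that $m>n$ and that Lemma \ref{family} applies, and form $B'$, $E'$ and $T'$ as in Lemma \ref{cone}. The restrictions $H^q(B')\to H^q(B)$ and $H^q(E')\to H^q(E)$ are isomorphisms for $q<m$. Therefore:
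\begin{itemize}
\item the map $R\to H^*(B)$ lifts to $H^*(B')$, and the lift vanishes on $J$;
\item the classes $p_j(T')$ satisfy the chosen equations over $R$;
\item $\int p^I(T')$ lies in the image of $R$ for every reduced $p^I$.
\end{itemize}
By the second point, $L_i(T')$ is an $R$-linear combination of reduced monomials. By the third, $\int L_i(T')$ is the image of an element $x\in R$. Its restriction to $B$ is $\int L_i(T_vE)$, which is zero by Lemma \ref{family}. So $x\in J$, and $\int L_i(T')=0$ by the first point.

Lemma \ref{family} also gives $\int L_i(t_vE')=0$, so $\delta\ell_i(f)=0$ by \eqref{difference}. Thus the non-zero class $\ell_i(f)$ lies in the image of $g^*:H^m(B)\to H^m(S^m)$.
\end{proof}

\begin{thm}\label{cohomology}
Let $M$ be a closed, connected, oriented manifold of dimension $d\geq6$, and let $B$ be one of the classifying spaces in Theorem \ref{B}. Then $H^*(B)$ is not finitely generated. In cases (ii) and (iii) it contains a free graded commutative algebra on classes $u_i\in H^{4i-d-1}(B)$, for all sufficiently large $i$.
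\end{thm}
\begin{proof}
Let $E\to B$ be the universal bundle, and let $f_i:S^m\to X_d$ be the maps of Theorem \ref{discs}(ii). In cases (i) and (iii), put $Y=X_d$. In case (ii), let $Y$ classify disc bundles with a framing of the vertical tangent bundle itself. Then the fibre of $Y\to X_d$ is $\Omega^dS^d$, whose homotopy groups are finite in degrees at least $d$, so a non-zero multiple of $f_i$ lifts to $Y$ for large $i$. We replace $f_i$ by this lift.

In each case, inserting disc bundles into $M$ turns a based map from a simply connected space to $Y$ into a map to $B$. In particular we obtain maps $g_i:S^m\to B$ with $g_i^*E\cong E_{f_i}$. If the Pontryagin classes of $T_vE$ are integral over $H^*(B)$, then Proposition \ref{hurewicz} gives, for all large $i$, classes $u_i\in H^m(B)$ with $g_i^*u_i\neq0$. These classes are indecomposable, so $H^*(B)$ is not finitely generated.

In case (i), suppose that $H^*(B)$ is finitely generated, and hence Noetherian. The Serre spectral sequence has $E_2=H^*(B)\otimes H^*(M)$, so $H^*(E)$ is a finitely generated $H^*(B)$-module. The Pontryagin classes are then integral, and we have just seen that this contradicts finite generation.

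In case (ii), the Pontryagin classes are zero. In case (iii), Randal-Williams \cite[Thm A]{RW18} proved that the tautological ring of $B$ is finitely generated, and that the subring of $H^*(E)$ generated by it and the characteristic classes of $T_vE$ is a finitely generated module over it. So the Pontryagin classes are integral in both cases, and the classes $u_i$ exist.

It remains to show that they generate a free algebra. Let $K_i=S^m$ if $m$ is odd and $K_i=\Omega S^{m+1}$ if $m$ is even. Then $H^*(K_i)$ is free graded commutative on one class $y_i$ of degree $m$. Since $Y$ is a loop space, any finite set of the $f_i$ extends to a map $\prod_iK_i\to Y$, and this gives a map $\prod_iK_i\to B$. The class $u_i$ pulls back to a non-zero multiple of $y_i$ plus a polynomial in the $y_j$ with $j<i$. These pullbacks are free generators of $H^*(\prod_iK_i)$.
\end{proof}

\section{Connection to finiteness in low dimensions}

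The preceding results show that the analogues of the Smale conjecture and of Kontsevich's finiteness conjecture have no orientable instances in high dimensions.

\begin{cor}
Let $M$ be a compact, connected, orientable manifold of dimension $d$.
\begin{itemize}
\item[(i)] If $d\geq5$, the identity component of $\Diff_\partial(M)$ is not homotopy equivalent to a Lie group. In particular, if $M$ is closed, there is no Riemannian metric on $M$ for which the inclusion of the isometry group into $\Diff(M)$ is a homotopy equivalence.
\item[(ii)] If $d\geq6$, neither $\Diff_\partial(M)$ nor $\BDiff_\partial(M)$ is homotopy equivalent to a finite-dimensional CW complex.
\end{itemize}
\end{cor}
\begin{proof}
A connected Lie group retracts to a compact one, so (i) follows from Theorem \ref{A}. The statement about $\Diff_\partial(M)$ in (ii) follows from Theorem \ref{A}(i), because the rational Hurewicz map of a connected $H$-space is injective.

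Suppose that $\BDiff_\partial(M)$ is equivalent to a finite-dimensional complex. Then so is its universal cover $B$. Let $E\to B$ be the universal bundle, glued to the trivial $M$-bundle along the boundary if $\partial M\neq\emptyset$. The cohomology of $E$ vanishes in large degrees, so the Pontryagin classes of $T_vE$ are nilpotent and hence integral. By Theorem \ref{discs}(ii) and Proposition \ref{hurewicz}, $B$ has non-zero homology in arbitrarily large degrees. This is a contradiction.
\end{proof}

\begin{rem}
We record what the method does not give.
\begin{itemize}
\item[(i)] It says nothing in dimension four. The next case down of Proposition \ref{links} would concern circles in $\R^3$, to which Theorem \ref{GK} does not apply.
\item[(ii)] In dimension five we obtain only families over Moore spaces. The rational statements would follow in this dimension if the homotopy groups of $\Diff_\partial(D^5)$ were known to be finitely generated.
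\item[(iii)] Orientability is needed to define the signatures in \eqref{difference}.
\item[(iv)] The classes $u_i$ are secondary signature classes. We do not decide whether the graph classes of \cite{Pr25} are non-zero for every fibre.
\end{itemize}
\end{rem}

\appendix
\section{Equivariant signatures}

Let $C_p$ act on a real vector space, preserving a possibly degenerate form $\alpha$. If $\alpha$ is symmetric, extend it to a hermitian form on the complexification. If $\alpha$ is skew-symmetric, do the same with $\sqrt{-1}\,\alpha$. The \emph{equivariant signature} $\sign(g,\alpha)$ is the character of the positive definite part minus that of the negative definite part. We use three immediate properties.
\begin{itemize}
\item If $\alpha$ is skew-symmetric, then $\sign(1,\alpha)=0$.
\item If $\alpha$ and $\alpha'$ are skew-symmetric, then $\sign(g,\alpha\otimes\alpha')=-\sign(g,\alpha)\sign(g,\alpha')$.
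\item If $\alpha$ is symmetric, its restriction to the invariants has signature $\frac1p\sum_g\sign(g,\alpha)$.
\end{itemize}

\begin{lem}\label{computation}
Let $k\leq r$ be odd and let $\widehat W_k\to Z_k$ be as in the proof of Proposition \ref{lens}. Modulo $p$, the signature of $\widehat W_k$ is zero if $k<r$ and is $\pm4^{r+1}$ if $k=r$.
\end{lem}
\begin{proof}
Let $V\to S^N$ be the pullback of $\widehat W$. Since $N\geq15$, restriction $H^q(V;\R)\to H^q(F;\R)$ is an isomorphism for $q\leq12$. So the classes of degree at most six form a $C_p$-invariant subring of $H^*(V;\R)$ that is isomorphic to $H^*(F;\R)$ with the monodromy action.

Let $\widetilde Z\to Z_k$ and $\widetilde W\to\widehat W_k$ be the $p$-fold covers. The Leray--Hirsch theorem gives an equivariant ring isomorphism
\[H^*(\widetilde W,\partial;\R)\cong H^*(\widetilde Z,\partial;\R)\otimes H^*(F;\R).\]
In the middle degree, the summands involving $H^0(F)$ and $H^6(F)$ are invariant, isotropic and orthogonal to the remaining summand. They therefore contribute nothing to the equivariant signature. The remaining summand is $H^k(\widetilde Z,\partial)\otimes H^3(F)$, with a tensor product of two skew-symmetric forms. The intersection form of $\widehat W_k$ is a positive multiple of the restriction to the invariants. Hence
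\[\sign\widehat W_k=\pm\frac1p\sum_{g\neq1}\sign(g,\widetilde Z)\,\chi(g),\]
with $\chi$ as in \eqref{character}.

The boundary of $\widetilde Z$ consists of $p$ copies of $S^{2k-1}$ with the scalar action. Filling them with discs does not change the equivariant signature. It gives a closed manifold with exactly $p$ fixed points, each with tangent representation $t^{\oplus k}$. If $g$ acts by the root of unity $\zeta\neq1$, the $G$-signature theorem \cite[\S6]{AS68} gives
\[\sign(g,\widetilde Z)=\pm p\left(\frac{\zeta+1}{\zeta-1}\right)^k,\]
with a sign that is independent of $g$. Since $(\zeta-\zeta^{-1})\frac{\zeta+1}{\zeta-1}=\zeta+2+\zeta^{-1}$, we obtain
\[\sign\widehat W_k=\pm\sum_{\zeta^p=1,\ \zeta\neq1}h(\zeta),\qquad h(t)=4(t-t^{-1})^{r-k}(t+2+t^{-1})^k.\]
The sum of an integral Laurent polynomial over all $p$-th roots of unity is divisible by $p$. So the signature is congruent to $\mp h(1)$, and $h(1)$ is zero for $k<r$ and $4^{r+1}$ for $k=r$.
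\end{proof}

\begin{thebibliography}{GRW23}\small
\bibitem[ABK72]{ABK72} P. Antonelli, D. Burghelea and P. Kahn, \emph{The non-finite homotopy type of some diffeomorphism groups}, Topology 11 (1972).
\bibitem[AS68]{AS68} M. Atiyah and I. Singer, \emph{The index of elliptic operators III}, Ann. of Math. 87 (1968).
\bibitem[BK23]{BK23} R. Bamler and B. Kleiner, \emph{Ricci flow and diffeomorphism groups of 3-manifolds}, J. Amer. Math. Soc. 36 (2023); \emph{Ricci flow and contractibility of spaces of metrics}, preprint (2019).
\bibitem[BW26]{BW26} B. Botvinnik and T. Watanabe, \emph{Brunnian links and Kontsevich graph complex I}, arXiv:2601.08200.
\bibitem[BBS24]{BBS24} R. Boyd, C. Bregman and J. Steinebrunner, \emph{Moduli spaces of 3-manifolds with boundary are finite}, preprint (2024).
\bibitem[CF64]{CF64} P. Conner and E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.
\bibitem[EE69]{EE69} C. Earle and J. Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. 3 (1969).
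\bibitem[Eb21]{Eb21} J. Ebert, \emph{Diffeomorphisms of odd-dimensional discs, glued into a manifold}, arXiv:2107.00903.
\bibitem[FH78]{FH78} F. T. Farrell and W. C. Hsiang, \emph{On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds}, Proc. Sympos. Pure Math. 32 (1978).
\bibitem[Ga01]{Ga01} D. Gabai, \emph{The Smale conjecture for hyperbolic 3-manifolds}, J. Differential Geom. 58 (2001).
\bibitem[GRW23]{GRW23} S. Galatius and O. Randal-Williams, \emph{Algebraic independence of topological Pontryagin classes}, J. Reine Angew. Math. 802 (2023).
\bibitem[GK15]{GK15} T. Goodwillie and J. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).
\bibitem[Ha83]{Ha83} A. Hatcher, \emph{A proof of the Smale conjecture}, Ann. of Math. 117 (1983).
\bibitem[HM97]{HM97} A. Hatcher and D. McCullough, \emph{Finiteness of classifying spaces of relative diffeomorphism groups of 3-manifolds}, Geom. Topol. 1 (1997).
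\bibitem[Ho72]{Ho72} R. Holzsager, \emph{Stable splitting of $K(G,1)$}, Proc. Amer. Math. Soc. 31 (1972).
\bibitem[KM63]{KM63} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963).
\bibitem[KS77]{KS77} R. Kirby and L. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton, 1977.
\bibitem[Ko94]{Ko94} M. Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics II, Birkh\"auser, 1994.
\bibitem[KK25]{KK25} M. Krannich and A. Kupers, \emph{Pontryagin--Weiss classes and a rational decomposition of spheres}, preprint (2025).
\bibitem[KrRW]{KrRW} M. Krannich and O. Randal-Williams, \emph{Diffeomorphisms of discs and the second Weiss derivative of $\mathrm{BTop}(-)$}, arXiv:2109.03500.
\bibitem[Ku19]{Ku19} A. Kupers, \emph{Some finiteness results for groups of automorphisms of manifolds}, Geom. Topol. 23 (2019).
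\bibitem[KuRW]{KuRW} A. Kupers and O. Randal-Williams, \emph{On diffeomorphisms of even-dimensional discs}, arXiv:2007.13884.
\bibitem[LM26]{LM26} J. Lobo Fernandes and S. Mu\~noz-Ech\'aniz, \emph{Diffeomorphism groups of solid tori and the rational pseudoisotopy stable range}, arXiv:2602.08140.
\bibitem[Me72]{Me72} W. Meyer, \emph{Die Signatur von lokalen Koeffizientensystemen und Faserb\"undeln}, Bonner Math. Schriften 53 (1972).
\bibitem[Pr25]{Pr25} N. Prigge, \emph{Characteristic classes of framed fibre bundles}, arXiv preprint (2025).
\bibitem[RW18]{RW18} O. Randal-Williams, \emph{Some phenomena in tautological rings of manifolds}, Selecta Math. 24 (2018).
\bibitem[RW24]{RW24} O. Randal-Williams, \emph{The family signature theorem}, Proc. Roy. Soc. Edinburgh Sect. A 154 (2024).
\bibitem[Wal99]{Wall} C. T. C. Wall, \emph{Surgery on compact manifolds}, second edition, Amer. Math. Soc., 1999.
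\bibitem[Wat09]{Wa09} T. Watanabe, \emph{On Kontsevich's characteristic classes for higher-dimensional sphere bundles II: higher classes}, J. Topol. 2 (2009).
\bibitem[We21]{We21} M. Weiss, \emph{Rational Pontryagin classes of Euclidean fiber bundles}, Geom. Topol. 25 (2021).
\end{thebibliography}

\end{document}
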